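\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\fp}{\mathfrak p}
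\newcommand{\vt}{\vartheta}
\newcommand{\D}{\Delta}
\newcommand{\Na}{\nabla}
\newcommand{\can}{\mathrm{can}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\SSC}{SSC}
\DeclareMathOperator{\Sym}{Sym}

\title{Koszul duality for real Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Koszul duality for almost split real forms of symmetrizable Kac--Moody groups. It matches free-monodromic tilting sheaves along real group orbits on the flag variety with semisimple complexes along orbits of symmetric subgroups of the Langlands dual group, compatibly with the Hecke actions. The real forms need not be quasi-split. The theorem extends both the duality of Bezrukavnikov--Yun for complex Kac--Moody groups and that of Bezrukavnikov--Vilonen and Ionov--Yun for quasi-split real groups. In finite type it gives Soergel's conjecture, at the trivial infinitesimal character, for every real semisimple algebraic group.
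\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Koszul duality for complex Kac--Moody groups}
The Koszul self-duality of category $\mathcal O$ \cite{S1,BGS} is a relation between Langlands dual groups $G$ and $\check G$. Bezrukavnikov and Yun \cite{BY} showed that it persists in infinite dimension. For a Kac--Moody group, semisimple complexes on $\check B\backslash\check G/\check B$ form a graded version of the monoidal category of free-monodromic tilting sheaves on $U\backslash G/U$. Modular and universal forms of their theorem were obtained in \cite{AMRW} and \cite{EE}.

\subsection{Soergel's conjecture}
In another direction, Soergel \cite{S2} conjectured that Vogan's character duality for real reductive groups \cite{V,ABV} comes from a Koszul duality. The conjecture was proved for $SO(n,1)$ by Halupczok \cite{Ha} and for quasi-split groups by Bezrukavnikov and Vilonen \cite{BV}. Ionov and Yun \cite{IY} introduced tilting sheaves along real group orbits, used them to reprove the quasi-split case, and left the other real groups as a problem.

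For loop groups, the geometry of Iwahori orbits on symmetric spaces was developed by Chen and Yi \cite{CY1,CY2}. Relations between real groups, loop spaces and coherent sheaves are studied in \cite{BZN,C}. We know of no earlier duality for general real Kac--Moody groups, even on Grothendieck groups.

\subsection{Main result: Koszul duality for real Kac--Moody groups}
Let $G$ be a symmetrizable Kac--Moody group with cocharacter lattice $Y$. We fix a diagram involution $\delta$ and two central elements of finite order, one in $G$ and one in $\check G$. In Section~\ref{S:sheaves} we attach two categories to these data.
\begin{itemize}
\item The category $\cM$ consists of free-monodromic sheaves on $G/U$ that are equivariant for a real form of $G$. It is a direct sum over a finite set of almost split real forms.
\item The category $\cD$ consists of sheaves on $\check G/\check B$ that are equivariant for (a finite cover of) a symmetric subgroup of $\check G$. It is a direct sum over a finite set of involutions of the first kind.
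\end{itemize}
In infinite type the orbits generally have infinite dimension and codimension, so we define both categories on finite-dimensional compact models. The standard and costandard objects $\D_x,\Na_x\in\cM$ and $\check\D_x,\check\Na_x\in\cD$, and the simple perverse sheaves $\IC_x\in\cD$, are indexed by a single set of parameters.

Let $\SSC(\cD)$ be the category of direct sums of shifts of the $\IC_x$, and let $\Tilt(\cM)$ be the category of tilting sheaves. Let $R$ be the completion of $R^\bullet=\Sym(Y_\CC)$ at the origin.

\begin{Thm}\label{T:main}
There are an additive functor $\kappa:\SSC(\cD)\to\Tilt(\cM)$ with $\kappa\circ[1]\cong\kappa$, and a permutation $x\mapsto x^\dagger$ of the parameters preserving the underlying twisted involution, with the following properties.
\begin{enumerate}
\item The functor $\kappa$ induces isomorphisms
$\Ext^\bullet(F,F')\otimes_{R^\bullet}R\xrightarrow{\sim}\Hom(\kappa F,\kappa F')$.
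\item It intertwines the actions of Soergel bimodules given by convolution on the two sides.
\item The object $\kappa(\IC_x)$ is the indecomposable tilting sheaf $\cT_{x^\dagger}$ with parameter $x^\dagger$. Every tilting sheaf is a direct sum of these, and $K^b(\Tilt(\cM))\cong\cM$.
\item There are natural isomorphisms
\[
\Ext^\bullet(F,\check\Na_x)\otimes_{R^\bullet}R\cong\Hom(\kappa F,\Na_{x^\dagger}),\qquad
\Ext^\bullet(\check\D_x,F)\otimes_{R^\bullet}R\cong\Hom(\D_{x^\dagger},\kappa F).
\]
\end{enumerate}
\end{Thm}

The existence of the tilting sheaves is part of the assertion. Along the way we prove parity vanishing for the $\IC_y$, so that Kazhdan--Lusztig--Vogan polynomials $P_{x,y}$ are defined in this generality. The stalks of tilting sheaves have ranks $P_{x,y}(1)$ (Corollary~\ref{C:mult}). This applies, for instance, to a real loop group acting on the complex affine flag variety.

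\subsection{Application to real semisimple groups}
In finite type the theorem solves the problem left open in \cite{IY}. For every real form of a connected semisimple group, it describes the Harish-Chandra modules with generalized trivial infinitesimal character as nilpotent modules over an Ext algebra on the dual side (Corollary~\ref{C:HC}). We do not treat singular or non-integral infinitesimal characters.

\subsection{Strategy of the proof}
The proofs in \cite{BV,IY} embed both categories into modules over a commutative ring, and they use quasi-splitness to do so. We argue differently.

Each side is generated under the Hecke action by certain clean objects $M_a$. Following Ostrik \cite{O}, it is therefore determined by the algebra formed by the spaces $\Hom(M_a\star K,M_b)$, where $K$ runs over Soergel bimodules. Generically this algebra is a twisted group algebra of a relative Weyl group $W'$. Its generators resemble the intertwining operators of Knapp and Stein \cite{KS}. Three things must be compared.
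\begin{enumerate}
\item The braid relations among the generators. These are matched by the Poincar\'e bundle on the product of the two dual compact tori.
\item The squares of the generators. These reduce to a computation in $SL_2$.
\item The integral structure along each wall of $W'$. We show that it is unique up to sign, by a Gelfand--Kirillov dimension argument of the kind used by Lepowsky \cite{Le}.
\end{enumerate}
No classification of real forms or of blocks is used.

\subsection{Organization of the paper}
Section~\ref{S:sheaves} defines the two categories. Section~\ref{S:hecke} constructs a Soergel functor for the Hecke category with the normalization that we need. Section~\ref{S:action} contains the rank one calculations and the generation statement. The two algebras are described in Section~\ref{S:int} and identified in Section~\ref{S:comp}. Section~\ref{S:parity} proves parity vanishing and a decomposition theorem for $\cD$. Section~\ref{S:KD} completes the proof and derives the corollaries.

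\section{Sheaves on Kac--Moody symmetric spaces}\label{S:sheaves}

All sheaves are sheaves of $\CC$-vector spaces, not necessarily of finite rank.

\subsection{The groups}
Fix dual lattices $X,Y$ with simple roots $\alpha_s\in X$ and simple coroots $\alpha_s^\vee\in Y$, indexed by the set $\Sigma$ of simple reflections of the Weyl group $W$. We assume that the Cartan matrix is symmetrizable and that both families are linearly independent. Let $\Phi$ be the set of real roots. For $J\subset\Sigma$ we have $W_J$ and $\Phi_J$, and the longest element $w_J$ when $J$ is of finite type.

Let $\delta$ be an automorphism of the based root datum with $\delta^2=1$. Choose $\delta$-fixed $\rho\in X_\QQ$ and $\rho^\vee\in Y_\QQ$ taking the value $1$ on the simple coroots and simple roots respectively.

Let $G\supset B=TU$ be the minimal complex Kac--Moody group and $G_c$ its unitary form \cite{KP,Ku}. Write $T=T_cT_+$, with $T_c=\Hom(X,S^1)$ and $T_+=Y\otimes\RR_{>0}$. Let $\be:Y_\RR\to T_c$ be the exponential map with kernel $Y$. The Iwasawa decomposition identifies $G_c$ with $G/UT_+$.

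Put $G_{c,w}=G_c\cap BwB$. Its closure $G_{c,\le w}$ is a compact semialgebraic set. Multiplication and inversion are continuous and semialgebraic on these sets, since they lift to products of the compact groups $G_{c,\le s}$.

Let $n_s$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ under the homomorphism $SL_2\to G$ attached to $s$, and define $n_w$ using a reduced word. We recall that
\begin{equation}\label{E:tits}
n_wn_{w^{-1}}=\be\big((\rho^\vee-w\rho^\vee)/2\big),
\end{equation}
and that $n_w$ intertwines the homomorphisms attached to $s$ and $s'$ when $w\alpha_s=\alpha_{s'}$. The same notation applies to the dual group $\check G$, for which $\check T_c=\Hom(Y,S^1)$.

\subsection{The spaces}
Let $\vt_0$ act on $G$ as the pinned automorphism $\delta$ followed by complex conjugation, and on $\check G$ as the pinned automorphism $\delta$. Fix central elements of finite order $z\in T_c$ and $\omega\in\check T_c$ with $\delta(z)=z^{-1}$ and $\delta(\omega)=\omega$. Put $\check z=\omega\,\be(\rho)$ and
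\[
\cX=\{\xi\in G_c\vt_0:\xi^2=z\},\qquad
\check\cX=\{\xi\in\check G_c\vt_0:\xi^2=\check z\}.
\]
These are the fixed loci of the involutions $\iota(\xi)=z\xi^{-1}$ and $\iota(\xi)=\check z\xi^{-1}$.

For $\xi\in\cX$, the involution $\Ad\xi$ defines a real form $G^\xi$. It is almost split, meaning that $\Ad\xi$ preserves the conjugacy class of $B$. For suitable $\delta$ and $z$ one obtains in this way every almost split real form of the derived Kac--Moody algebra \cite{BBBR}, and every real form of a semisimple group. For $\xi\in\check\cX$, the involution $\Ad\xi$ is holomorphic.

A \emph{twisted involution} is an element $\theta=w\delta\in W\delta$ with $\theta^2=1$. We order twisted involutions by the Bruhat order on $w$, and put
\[
n_\theta=n_w\vt_0,\qquad
d(\theta)=\tfrac12\big(\ell(w)+\rk X^{-\theta}-\rk X^{-\delta}\big),\qquad
p(\theta)=\ell(w)-d(\theta).
\]
The space $\cX$ is the union of the strata $\cX_\theta=\cX\cap G_{c,w}\vt_0$. The sets $\cX_{\le\theta}$ are compact and semialgebraic. We call $\cX\cap T_cn_\theta$ the \emph{core} of $\cX_\theta$. The same definitions apply to $\check\cX$.

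\begin{Lem}\label{L:core}
Each stratum of $\cX$ or $\check\cX$ is a manifold. It is a vector bundle over its core, equivariantly for the compact torus.
\end{Lem}

\begin{proof}
We treat $\cX$; the other case is identical. An element $\xi\in G_{c,w}\vt_0$ lies in $UaT_cn_\theta U$ for a unique $a\in T_+$. Put $f(\xi)=\langle\rho-\theta\rho,\log a\rangle$. The involution $\iota$ replaces $a$ by $\theta(a)^{-1}$, so it preserves $f$.

A reduced word for $w$ gives coordinates $G_{c,w}\cong\CC^{\ell(w)}\times T_c$. A calculation in $SU(2)$ shows that $\log a=\frac12\sum_j\log(1+|\zeta_j|^2)\beta_j^\vee$, where $\beta_j$ runs over $\Phi^+\cap w\Phi^-$. Since $\langle\rho-w\rho,\beta_j^\vee\rangle>0$, the function $f$ is a proper Morse--Bott function whose critical set is its minimum $T_cn_\theta$. It is invariant under $T_c$. These properties pass to the fixed locus of $\iota$.
\end{proof}

\subsection{Parameters}
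Following \cite{AdC}, we call a \emph{parameter} a triple $x=(\theta,\chi,\check\chi)$ consisting of a twisted involution and two characters
\[
\chi:Y^\theta\to S^1,\quad\chi\circ(1+\theta)=\omega,\qquad
\check\chi:X^{-\theta}\to S^1,\quad\check\chi\circ(1-\theta)=z.
\]
There are finitely many parameters over each $\theta$. Put
\[
O_x=\{h\in T_c:h\,\be(\rho^\vee/2)|_{X^{-\theta}}=\check\chi\},\qquad
\check O_x=\{h\in\check T_c:h\,\be(-\rho/2)|_{Y^\theta}=\chi\}.
\]
The element $n_\theta$ acts on $T_c$ by $-\theta$ and on $\check T_c$ by $\theta$. Hence \eqref{E:tits} shows that $O_xn_\theta$ and $\check O_xn_\theta$ are connected components of the cores of $\cX_\theta$ and $\check\cX_\theta$. Each is a single orbit of the compact torus. Their fundamental groups are $Y^\theta$ and $X^{-\theta}$, and the orbit maps induce $1+\theta$ and $1-\theta$.

Let $R_\theta=R/(Y^{-\theta})$. This is the ring of formal functions on $X_\CC^\theta$.

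\subsection{The real case}
Let $H\to G$ be the finite central cover with cocharacter lattice $\ker\omega$. On the component of $\cX_\theta$ containing $O_xn_\theta$, let $\cL_x$ be the local system given by the completion of $\CC[Y^\theta]$ at $\chi$, placed in degree $-p(\theta)$. Let $\D_x$ and $\Na_x$ be its $!$- and $*$-extensions. Let $\cM\subset D^b(\cX)$ be the full triangulated subcategory generated by the $\D_x$.

The logarithm of monodromy along the torus of $H$ makes $\cM$ an $R$-linear category, and the stalks of $\cL_x$ are free of rank one over $R_\theta$. An object is \emph{tilting} if its $*$- and $!$-restrictions to all strata are finite direct sums of the $\cL_x$. Like \cite{Ta,EE}, we use sheaves of infinite rank in place of pro-objects.

\subsection{The symmetric case}
Let $H\to\check G$ be the finite central cover with cocharacter lattice $\ker z$. On the component of $\check\cX_\theta$ containing $\check O_xn_\theta$, let $\check\cL_x$ be the rank one local system with monodromy $\check\chi$, placed in degree $0$. It is equivariant for the compact torus of $H$. Let $\check\D_x$ and $\check\Na_x$ be its two extensions. Let $\cD$ be the full triangulated subcategory of the equivariant derived category generated by the $\check\D_x$.

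Equivariant cohomology makes Ext groups in $\cD$ into $R^\bullet$-modules. We use the perversity $d$, so that $\IC_x$ is the intermediate extension of $\check\cL_x[d(\theta)]$. By \eqref{E:dim} below this is the middle perversity.

\begin{Rem}\label{R:model}
The conjugacy class of $\xi\in\cX$ is $G_c^\xi\backslash G/UT_+$. If $G$ is reductive, then $G_c^\xi$ is a maximal compact subgroup of $G^\xi$, and the components of the strata correspond to the $G^\xi$-orbits on $G/B$. Since $G^\xi/G_c^\xi$ is contractible, complexes on this class that are locally constant along strata are the same as $G^\xi$-equivariant monodromic complexes on $G/U$. In the same way, $\cD$ is a sum of twisted $\check G^\xi$-equivariant derived categories of $\check G/\check B$. In infinite type we take the compact model as the definition of these equivariant categories.
\end{Rem}

\subsection{Conventions}
Until the end of Section~\ref{S:comp} we treat the two cases together, and we omit the checks on spaces and sheaves. The letters $B,T,U$ refer to $H$ or to its quotient $G$ or $\check G$. In both cases $\alpha_s\in X$ and $\alpha_s^\vee\in Y\subset R$.

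In the symmetric case we suppress even shifts and write $\Hom$ for $\prod_n\Ext^{2n}$. A pair $(F,F')$ is called \emph{good} if $\Ext^n(F,F')$ vanishes for $n\ne0$ in the real case, and for odd $n$ in the symmetric case.

By Lemma~\ref{L:core}, every pair $(\D_x,\Na_y)$ is good, and $\Hom(\D_x,\Na_y)$ is $R_\theta$ if $x=y$ and zero otherwise. In the real case this uses the fact that Ext groups between finitely generated modules over a completion of $\CC[Y^\theta]$ may be computed over $\CC[Y^\theta]$. We write $\can$ for the canonical map from a standard object to the corresponding costandard one.

\section{The Hecke category and its Soergel functor}\label{S:hecke}

We need the equivalence of \cite{BY} together with an explicit compatibility with the braid relations. We give a short proof, based on total positivity, that provides it.

\subsection{Convolution}
Put $C_w=H_c\cap UT_+n_wU\cong\CC^{\ell(w)}$. Then $H_{c,w}=C_w\times T_c$, and multiplication gives $C_w\times C_v\cong C_{wv}$ when lengths add. Let $m$ denote either the multiplication of $H_c$ or the action $(\xi,k)\mapsto k^{-1}\xi k$ on $\cX$.

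In the symmetric case we use $T_c\times T_c$-equivariant complexes on $H_c$. The convolution $F\star K$ is obtained by descending $F\boxtimes K$ along the middle copy of $T_c$ and applying $m_!$. The objects $\D_w,\Na_w$ are the two extensions of the constant sheaf on $H_{c,w}$.

In the real case we put $F\star K=m_!(F\boxtimes K)[\dim T_c]$. Let $\Lambda$ be the localization of $\CC[\pi_1T_c]$ at the augmentation ideal; its completion is $R$. Let $C_w(\RR)\cong\RR^{\ell(w)}$ be the real locus for the split form. The objects $\D_w,\Na_w$ are the two extensions of the local system on $C_w\times T_c$ given by the module $\Lambda$, tensored with the line $H_c^*(C_w(\RR))^*$ of degree $-\ell(w)$. Morphism spaces between such objects are finite over $\Lambda$, and we always complete them.

The following facts come from standard calculations on $\PP^1$; see \cite[Appendix C]{BY} and \cite{Ta,EE}.
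\begin{itemize}
\item The unit is $\one=\D_1$. When lengths add, we have $\D_w\star\D_v=\D_{wv}$ and $\Na_w\star\Na_v=\Na_{wv}$, compatibly with $\can$.
\item The object $\D_w$ is invertible, with inverse $\Na_{w^{-1}}$. The cone of $\can:\D_s\to\Na_s$ is the cone of $\alpha_s^\vee:\one\to\one$.
\item There is a self-dual object $K_s$ with triangles $\D_s\to K_s\to\one$ and $\one\to K_s\to\Na_s$. In the symmetric case it is the constant sheaf on $H_{c,\le s}$.
\end{itemize}
It follows that convolution with $K_s$ preserves objects with a $\D$-flag and objects with a $\Na$-flag. Let $\cH$ be the category of direct sums of products of the $K_s$, and let $\cH_I$ be its analogue for $I\subset\Sigma$. Let $R_w$ be the $R$-bimodule of functions on the graph of $w$, so that $R_w\otimes_RR_v=R_{wv}$.

\begin{Prop}\label{P:V}
In both cases there is a monoidal functor $\VV$ to $R$-bimodules, defined on sums of products of the objects $\D_w,\Na_w,K_s$, with the following properties.
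\begin{enumerate}
\item There are isomorphisms $\VV\D_w\cong R_w$ that are compatible with products when lengths add.
\item $\VV K_s\cong R\otimes_{R^s}R$.
\item $\VV$ is bijective on $\Hom(K,K')$ and on $\Hom(K,\Na_w)$ for $K,K'\in\cH$.
\end{enumerate}
\end{Prop}

\begin{proof}
In the symmetric case $\VV$ is completed equivariant cohomology. It is monoidal by the K\"unneth formula, and the fundamental classes of the $C_w$ give (1).

In the real case let $\Pi\subset U^-$ be the monoid generated by the negative simple root subgroups at parameters $\ge0$. We view it in $H/UT_+=H_c$. By the rank two identities of \cite{L2}, every reduced word for $w$ gives a homeomorphism from $\RR_{>0}^{\ell(w)}$ onto $\Pi_w=\Pi\cap BwB$. This set is open in $C_w(\RR)$. The maps $\RR_{\ge0}^n\to U^-$ are proper, because the sum of the parameters is a character of $U^-$. Hence $\Pi$ is locally closed in each $H_{c,\le w}$, and its multiplication is proper there.

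Put $\VV K=H_c^*(\Pi,K)$, completed, with its left and right monodromy actions. Identify $H_c\times H_c$ with $H\times^{UT_+}H/UT_+$. Pullback along the map from $\Pi\times T_c\times\Pi$ given by $(g,h,g')\mapsto(gh,h^{-1}g')$ defines an associative natural map
\begin{equation}\label{E:mon}
R\Gamma_c(\Pi,K\star K')\to R\Gamma_c(\Pi,K)\otimes^L_\Lambda R\Gamma_c(\Pi,K').
\end{equation}
By the definition of $\D_w$ we have $R\Gamma_c(\Pi,\D_w)=\Lambda$. For $(K,K')=(\D_w,\D_v)$ with lengths adding, \eqref{E:mon} is the K\"unneth isomorphism for $\Pi_{wv}=\Pi_w\times\Pi_v$. This gives (1).

Suppose $ws>w$. Let $N$ be the local system on $H_{c,\le s}$ obtained from $\Lambda$ by killing the monodromy along $\alpha_s^\vee$. Both $\D_w\star N$ and $\D_w\star N\star\D_s$ are extensions by zero of shifted local systems on $H_{c,w}\cup H_{c,ws}$. Since $\Pi_w\cup\Pi_{ws}=\Pi_w\times[0,\infty)$, both sides of \eqref{E:mon} vanish for $(\D_w\star N,\D_s)$. So \eqref{E:mon} for $(\D_{ws},\D_s)$ is an isomorphism modulo $\alpha_s^\vee$, and hence is an isomorphism by Nakayama's lemma. By d\'evissage and associativity, \eqref{E:mon} is always an isomorphism.

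In both cases the two triangles for $K_s$ exhibit $\VV K_s$ as the fibre product of $R$ and $R_s$ over $R/\alpha_s^\vee$. This gives (2).

If $K$ has a $\D$-flag, every map $K\to\one$ factors through the restriction of $K$ to $T_c$. The corresponding statement holds after applying $\VV$, since $\Hom(R_w,R)=0$ for $w\ne1$. Thus $\VV$ is bijective on $\Hom(K,\one)$. Part (3) follows by adjunction, since $K\star\D_{w^{-1}}$ has a $\D$-flag for $K\in\cH$.
\end{proof}

\subsection{Notation}\label{SS:e}
We use $\VV$ to identify $\cH$, in both cases, with the category of Bott--Samelson bimodules. Let $D_w=\prod\beta^\vee$, the product over $\beta\in\Phi^+\cap w\Phi^-$. We normalize $\VV\Na_w=R_w$ so that $\VV(\can)$ is left multiplication by $D_w$. These identifications are again compatible with products when lengths add.

For a reduced word of $w$, let $K_w\in\cH$ be the corresponding product and $e_w:K_w\to\Na_w$ the product of the maps $K_s\to\Na_s$. The fibre of $e_w$ has a $\Na$-flag. Hence every map $K\to\Na_w$ with $K\in\cH$ factors through $e_w$. If $w^{-1}$ is given the reversed word, then $e_w\otimes e_{w^{-1}}$ composed with the coevaluation $\one\to K_w\star K_{w^{-1}}$ is $D_w$ up to a unit. It suffices to check this for $w=s$, where it is immediate.

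\section{The Hecke action and minimal parameters}\label{S:action}

\subsection{Rank one}
Let $s\in\Sigma$ and $\alpha=\alpha_s$. Define $\theta*s$ to be $\theta$ if $\theta\alpha<0$, to be $s\theta$ if $\theta\alpha=\alpha$, and to be $s\theta s$ otherwise. In the last case we call $s$ a \emph{complex ascent} of $\theta$. We call $s$ \emph{null} for $(\theta,\chi,\check\chi)$ if $\theta\alpha=-\alpha$ and $\check\chi(\alpha)=-1$.

Suppose that $\theta\alpha>0$ and put $\theta'=\theta*s$. Then $d(\theta')=d(\theta)+1$. The set $\cX_\theta\cup\cX_{\theta'}$ is stable under the compact group $H_{c,\le s}$. So convolution with sheaves on this group commutes with restriction to this set and with both extensions from it. Let $i$ be the inclusion of $\cX_\theta$. The next lemma is a form of the calculations in \cite[Lemma 3.5]{LV} and \cite[\S6]{IY}.

\begin{Lem}\label{L:rk1}
Let $x=(\theta,\chi,\check\chi)$, and let $y$ be a parameter over $\theta'$.
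\begin{enumerate}
\item If $s$ is a complex ascent, then $\D_x\star\D_s\cong\D_{xs}$ and $\Na_x\star\Na_s\cong\Na_{xs}$, compatibly with $\can$. Here $xs=(s\theta s,\chi\circ s,\check\chi\circ s)$.
\item If $s$ is null for $y$, then $\D_y\star K_s=\Na_y\star K_s=0$.
\item If $s$ is not null for $y$, then $\cL_y$ is a direct summand of $(\D_x\star K_s)|_{\cX_{\theta'}}$ for some $x$ over $\theta$.
\item Suppose $\theta\alpha=\alpha$, so that $\chi(\alpha^\vee)=\pm1$. In the diagram
\[
i^!(\Na_x\star\Na_s)\longrightarrow i^*(\Na_x\star\Na_s)\xleftarrow{\ \can\ }i^*(\D_x\star\D_s)
\]
both ends are isomorphic to $\cL_{x'}$ for one parameter $x'$. Both arrows are invertible after inverting $\alpha^\vee$. The resulting map from left to right is a unit times $(\alpha^\vee)^{\chi(\alpha^\vee)}$.
\item The triangulated categories generated by all standard objects, and by all costandard objects, are stable under $\star K_s$.
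\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that $s$ is a complex ascent. Unique factorization in Bruhat cells shows that $\cX_\theta\times^{T_c}H_{c,\le s}\to\cX_\theta\cup\cX_{\theta'}$ is a homeomorphism. On cores we have $n_s^{-1}hn_\theta n_s=s(h)n_s^{-2}n_{\theta'}$. Since $s\rho=\rho-\alpha$ and $s\rho^\vee=\rho^\vee-\alpha^\vee$, this gives (1). Parts (3) and (5) follow in this case.

Now suppose $\theta\alpha=\alpha$. Let $P=LU_P$ be the minimal parabolic subgroup attached to $s$. The element $n_\theta$ normalizes $L$. It acts on the corresponding $SL_2$ by complex conjugation in the real case, and trivially in the symmetric case. The projection
\[
Pn_\theta P=U_PLn_\theta U_P\to Ln_\theta
\]
is $L$-equivariant and commutes with $\iota$. It maps the manifold $\cX_\theta\cup\cX_{\theta'}$ to $(Ln_\theta)^\iota$ and is the identity on cores. It is transversal to the $(B\cap L)$-orbits, because the $L_c$-orbits are. So all our sheaves are pulled back from $(Ln_\theta)^\iota$, compatibly with convolution and with $i^!$. We may therefore compute with the orbits of $L^\xi$ on $\PP^1$. This gives (5).

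The lower stratum in $\PP^1$ consists of two points, of $\RR\PP^1$, or of everything. Removing one point from it leaves a Euclidean space. Hence $i^*(\D_x\star\D_s)$ is the $n_s$-conjugate of $\cL_x$, twisted by an orientation system. It is thus some $\cL_{x'}$, and $x\mapsto x'$ is a bijection. By adjunction, the left end in (4) is also a single $\cL_{x''}$. We will have $x''=x'$ once both arrows are known to be generically invertible.

\emph{The symmetric case.} An element of $\check O_xn_\theta$ acts on the root vector for $s$ by $-\chi(\alpha^\vee)$. If $\chi(\alpha^\vee)=-1$, the lower stratum is all of $\PP^1$. Then the left arrow is invertible, and the right arrow is $H_c^*(\CC)\to H^*(\CC)$, which is the Euler class $\pm\alpha^\vee$.

If $\chi(\alpha^\vee)=1$, the strata are $\{0,\infty\}$ and $\CC^\times$. The two convolutions of the skyscraper sheaf at $0$ are the two extensions of the constant sheaf on $\PP^1-\{0\}$. At $\infty$ the left arrow is the Euler class and the right arrow is invertible. At $0$ both ends vanish and the middle term is torsion. This proves (4).

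The monodromy of $\cL_y$ around $\CC^\times$ is $\check\chi_y(\alpha)$. Indeed, a half-turn in $SO(2)$ followed by a half-turn in the diagonal torus is a loop in $SU(2)$. It maps to a generator of $\pi_1(\CC^\times)$, and to the loop $\pm\alpha$ in $\check O_y$. If the monodromy is $-1$, we get (2). Otherwise $\cL_y$ extends to an equivariant local system on $\PP^1$. Taking for $\cL_x$ its restriction to a closed orbit gives (3).

\emph{The real case.} An element $hn_{\theta'}\in O_yn_{\theta'}$ acts on $SL_2$ as the compact conjugation followed by $\Ad h$, and $\alpha(h)=-\check\chi_y(\alpha)$. So $s$ is null for $y$ exactly when this real form is $SU(2)$. In that case (2) holds because the indecomposable tilting sheaf of full support on $\PP^1$ has no cohomology.

Otherwise the real form is split. The $L_c$-conjugacy class is then finitely covered by the product of $S^2$ and a torus, and the lower stratum is the equator. Let $\mu$ be the monodromy of $\cL_x$ along the equator, that is, along $\alpha^\vee\in Y^\theta$. If $\chi(\alpha^\vee)=-1$, then $\mu-1$ is a unit of $R_\theta$. If $\chi(\alpha^\vee)=1$, it is a unit times $\alpha^\vee$.

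The stalk of $\D_x\star\D_s$ at a pole is the cohomology of a circle with coefficients in a rank one $R_\theta$-local system, shifted by $p(\theta)+1$. Around this circle $\cL_x$ contributes $\mu$ and $\D_s$ contributes $\mu^{-2}$. So the stalk is $R_\theta/(\mu-1)$, in degree $-p(\theta)=-p(\theta')$. It is zero if $\chi(\alpha^\vee)=-1$, and it is $R_{\theta'}$ if $\chi(\alpha^\vee)=1$.

The equator has two sides. Hence the cone of the left arrow in (4) has stalk $0$ or $R_{\theta'}^{\oplus2}$ respectively, in degree $-p(\theta)$. The cone of the right arrow is $\cL_x/\alpha^\vee$, with stalk $R_{\theta'}$ in the same degree. The exponent in (4) is therefore $0-1$ or $2-1$, as claimed.

For (3), note that
\[
(1+\theta)\eta=(1+\theta')\eta+\langle\alpha,\eta\rangle\alpha^\vee\qquad(\eta\in Y).
\]
So any extension $\chi$ of $\chi_y$ to $Y^\theta$ with $\chi(\alpha^\vee)=1$ satisfies $\chi\circ(1+\theta)=\omega$. Take $x$ with this character, on the lower component in the conjugacy class of $O_yn_{\theta'}$. Translation by the central torus of $L$ with cocharacter lattice $Y^{\theta'}$ commutes with convolution. Therefore the local system just computed is $\cL_y$ on the component of $y$.
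\end{proof}

In the symmetric case the lower stratum meets every line, and it has real codimension two wherever the upper stratum is present. By induction on $\theta$,
\begin{equation}\label{E:dim}
\dim_\RR\check\cX_\theta=2d(\theta)+\rk X^{-\delta}.
\end{equation}

\subsection{Minimal parameters}
A parameter $a$ over $\theta$ is \emph{minimal} if every $s$ with $\theta\alpha_s<0$ is null for $a$. Let $J=J_a$ be the set of these $s$. It is a descent set, so it is of finite type. Since $\theta=-1$ on $\Phi_J$, the element $w_J\theta$ maps every simple root to a positive root. Hence $\theta=w_J\delta$ and $\delta J=J$.

\begin{Lem}\label{L:clean}
If $a$ is minimal, then $\can:\D_a\to\Na_a$ is an isomorphism.
\end{Lem}

\begin{proof}
Both sheaves are supported in $L_J\vt_0$, where $L_J$ is the standard reductive Levi subgroup. So we may assume that the group is $L_J$. In the real case, the real form attached to $a$ is compact modulo its centre, so there is a single orbit.

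In the symmetric case the cone $C$ of $\can$ is constructible, and $C\star K_s=0$ for $s\in J$. Suppose $C\ne0$. Choose a maximal stratum $\eta<\theta$ in its support, and $s\in J$ with $\eta\alpha_s>0$. On some line of type $s$, the complex $C$ is nonzero and is either constant or supported on at most two points. It then has nonzero cohomology on this line, a contradiction.
\end{proof}

We write $M_a=\D_a=\Na_a$. We have $M_a\star K_s=0$ for $s\in J_a$. A \emph{Bott--Samelson object} is a product $M_a\star K_{s_1}\star\dots\star K_{s_n}$. Its \emph{type} is $\eta=\theta_a*s_1*\dots*s_n$, and it is supported on $\cX_{\le\eta}$.

\begin{Prop}\label{P:gen}
For every parameter $y$ over $\theta$, there is a Bott--Samelson object of type $\theta$ whose restriction to $\cX_\theta$ has $\cL_y$ as a direct summand. The following three families generate the same thick subcategory: the Bott--Samelson objects of type $\le\theta$, the standard objects over twisted involutions $\le\theta$, and the corresponding costandard objects.
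\end{Prop}

\begin{proof}
If $y$ is minimal, take $M_y$. Otherwise some $s$ with $\theta\alpha_s<0$ is not null for $y$, and we use Lemma~\ref{L:rk1}(3) and induction. By Lemmas~\ref{L:rk1}(5) and \ref{L:clean}, Bott--Samelson objects are built from standard objects and also from costandard objects. The second assertion follows from the first by induction on $\theta$.
\end{proof}

In particular, $\cM$ and $\cD$ contain the costandard objects, and their morphism spaces are finite over $R$.

\section{Intertwining operators}\label{S:int}

Fix $J=J_a$ for some minimal parameter $a$, and put $\theta=w_J\delta$. Put $S=R_\theta=R/\fp$, and let $Q$ be the fraction field of $S$. A coroot lies in $\fp$ exactly when it belongs to $\Phi_J^\vee$. The \emph{relative Weyl group} is
\[
W'=\{w\in W^\delta:w\Phi_J^+=\Phi_J^+\}.
\]
It commutes with $\theta$. It acts faithfully on $S$, because the pointwise stabilizer of $X^\theta$ in $W$ is $W_J$. The next lemma is of a known kind; compare \cite[\S5]{L1} and \cite[\S4]{RV}.

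\begin{Lem}\label{L:W}
For $s\notin J$ such that $I=J\cup\{s,\delta s\}$ is of finite type, put $t_I=w_Iw_J$.
\begin{enumerate}
\item The $t_I$ are Coxeter generators of $W'$, and $W'\cap W_I=\{1,t_I\}$. A word in them is reduced if and only if the lengths in $W$ add.
\item If $w\in W^\delta$ and $w^{-1}\Phi_J^+=\Phi_{J'}^+$ for some $J'\subset\Sigma$, then $J'=J$.
\end{enumerate}
\end{Lem}

\begin{proof}
An element of $O_an_\theta$ defines a real form of the reductive group $L_I\subset G$. The standard parabolic subgroup of type $J$ and its opposite are both real. Their common Levi factor is compact modulo its centre, so they are minimal real parabolic subgroups, and hence conjugate. Thus $w_I$ normalizes $J$, and $t_I$ is an involution in $W'$.

Let $w$ be as in (2), and let $s\notin J$ be arbitrary. The roots $w^{-1}\alpha_s$ and $w^{-1}\alpha_{\delta s}$ have the same sign, and this is the sign of all of $w^{-1}(\Phi_I^+-\Phi_J)$. If $w\ne1$, the sign is negative for some $s$. Then $I$ is of finite type and $\ell(t_Iw)=\ell(w)-\ell(t_I)$. By induction $w$ is a product of the $t_I$. This proves (2), the generation statement, and the description of $W'\cap W_I$.

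Put $P_I=\{w\in W':w^{-1}\Phi_I^+\subset\Phi^+\}$. Then $1\in P_I$, and $P_I$ is disjoint from $t_IP_I$. If $w\in P_I$ and $wt_{I'}\notin P_I$, then $w^{-1}\Phi_I\subset\Phi_{I'}$, so $t_Iw=wt_{I'}$. By the criterion of \cite[IV, \S1.7, Proposition 6]{Bo}, these three properties imply that $W'$ is a Coxeter group and that $P_I$ is the set of elements lengthened by $t_I$. For $w\in P_I$ we have $\ell(t_Iw)=\ell(t_I)+\ell(w)$.
\end{proof}

For $t=t_I$, let $\varpi=\varpi_t\in S$ be the image of $\alpha_s^\vee$. Then $t$ acts on $S$ as a reflection, with $t\varpi=-\varpi$. The coroots that map to nonzero multiples of $\varpi$ are exactly those of $\Phi_I-\Phi_J$.

For $w\in W'$ the elements $n_w$ and $n_\theta$ commute, since $n_wn_{w_J}=n_{ww_J}=n_{w_J}n_w$. So we can define a parameter $aw$ by
\[
O_{aw}=w^{-1}O_a,\qquad\check O_{aw}=w^{-1}\check O_a.
\]
Minimality means that the roots of $J$ are trivial on $O_a$. Hence $W'$ acts on the minimal parameters over $\theta$.

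\begin{Prop}\label{P:tau}
Let $a,b$ be minimal with $J_a=J$, and let $w$ be minimal in $W_Jw$. Then $\Ext^\bullet(M_a\star\D_w,M_b)=0$ unless $w\in W'$ and $b=aw$. In that case the pair is good, and $\Hom(M_a\star\D_w,M_b)$ is free of rank one over $S$.

One can choose generators $\tau_{a,w}$, with $\tau_{a,1}=\mathrm{id}$, such that whenever lengths add,
\begin{equation}\label{E:braid}
\tau_{aw,v}\circ(\tau_{a,w}\star1)=c_a(w,v)\,\tau_{a,wv},
\end{equation}
with the same constants $c_a(w,v)\in\CC^\times$ in the real and the symmetric case.
\end{Prop}

\begin{proof}
\emph{Vanishing.} For $v\in W_{J_b}$, the object $M_b\star\Na_v$ is a shift of $M_b$. So we may assume that $w$ is minimal in $W_JwW_{J_b}$. Since $M_b=\Na_b$, we must restrict $M_a\star\D_w$ to $\cX_{\theta_b}$. If the restriction is nonzero, then $\xi k=k\xi'$ for some $\xi\in\cX_\theta$, $\xi'\in\cX_{\theta_b}$ and $k\in BwB$. Comparing Bruhat cells gives $w_J\delta(w)=ww_{J_b}$. By minimality $\delta(w)=w$. Then $w^{-1}\theta w=\theta_b$, and so $w^{-1}\Phi_J^+=\Phi_{J_b}^+$. By Lemma~\ref{L:W}, $J_b=J$ and $w\in W'$.

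\emph{The stalks.} Let $w\in W'$, and let $\xi'=hn_\theta$ be in the core. The unipotent group $V_w=U\cap w^{-1}U^-w$ is stable under $\Ad\xi'$. For $k\in H_{c,w}$, write $k^{-1}B=uw^{-1}B$ with $u\in V_w$. We claim that $k\xi'k^{-1}\in\cX_\theta$ if and only if $u\in V_w^{\xi'}$. The ``if'' part holds because $n_w$ preserves the core. Conversely, if $k\xi'k^{-1}\in\cX_\theta$, then the point $uw^{-1}P_J$ of $H/P_J$ is fixed by $\xi'$, and this point determines $u$.

So on the core we have
\begin{equation}\label{E:psi}
M_a\star\D_w=w^*\cL_a\otimes o_w.
\end{equation}
In the symmetric case $o_w=H_c^*(V_w^{\xi'})$, and it is trivialized by the complex orientation. In the real case $o_w$ is the tensor product of the orientation lines of two real forms of $\operatorname{Lie}V_w$. One is defined by $\xi'$. The other is the split form, which is the tangent space of $C_w(\RR)$ at $n_w$.

When lengths add, $V_{wv}=V_v\cdot n_v^{-1}V_wn_v$, compatibly with $\xi'$. Therefore composing two identifications \eqref{E:psi} gives the identification for $wv$, the lines $o_w$ being multiplied by the K\"unneth formula.

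\emph{Removing the twists.} For $\lambda\in X_\RR$, let $\cN_\lambda$ be the local system of functions on $T_c$ spanned by the branches of $h^\lambda$. Define $\cN_\lambda$ on $\check T_c$ similarly for $\lambda\in Y_\RR$.

Consider the real case. An orientation of a real form determines a ray in $\det\operatorname{Lie}V_w$. The phase between our two rays is a function of $h$ whose square is a constant times $h^{w^{-1}\rho-\rho}$. This identifies $o_w$ with $\cN_{(w^{-1}\rho-\rho)/2}$, compatibly with products.

Up to its shift, $\cL_a$ is a rank one local system tensored with the unipotent free-monodromic one. The latter is the sheaf of flat sections of the translation-invariant connection given by the inclusion $Y^\theta_\RR\subset S$, suitably scaled. It is therefore canonically $W'$-equivariant, and we may discard it. After tensoring with $\cN_{\rho/2}$, the operation \eqref{E:psi} becomes plain pullback by $w$. It is applied to a rank one local system $\cN_a'$ on $O_a$, whose monodromy is the restriction to $Y^\theta$ of any element of $\check O_a$.

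In the symmetric case we tensor with $\cN_{-\rho^\vee/2}$. Its restriction to the core is $W'$-equivariant, because $\rho^\vee-w\rho^\vee$ is fixed by $\theta$ and so vanishes on $X^{-\theta}$. Again \eqref{E:psi} becomes pullback by $w$. It is applied to a rank one local system $\cN_a''$ on $\check O_a$, whose monodromy is the restriction to $X^{-\theta}$ of any element of $O_a$.

In both cases we conclude that \eqref{E:psi} is $\cL_{aw}$. This proves the first part of the proposition. A choice of isomorphisms $w^*\cN_a'\cong\cN'_{aw}$, respectively $w^*\cN_a''\cong\cN''_{aw}$, gives generators that satisfy \eqref{E:braid} with some constants $c'$, respectively $c''$.

\emph{The Poincar\'e bundle.} Consider the line bundle on $T_c\times\check T_c$ whose sections are the functions on $Y_\RR\times X_\RR$ with
\[
f(\eta+\eta_0,\lambda+\lambda_0)=e^{2\pi i\langle\lambda_0,\eta\rangle}f(\eta,\lambda)
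\qquad(\eta_0\in Y,\ \lambda_0\in X).
\]
It carries the $W$-invariant connection $d-2\pi i\langle\lambda,d\eta\rangle$. This connection is flat on $O_a\times\check O_a$, since $Y^\theta$ is orthogonal to $X^{-\theta}$. Its monodromies along $\eta_0\in Y^\theta$ and $\lambda_0\in X^{-\theta}$ are $e^{2\pi i\langle\lambda,\eta_0\rangle}$ and $e^{-2\pi i\langle\lambda_0,\eta\rangle}$. So we can identify its sheaf of flat sections with $\cN_a'\boxtimes(\cN_a'')^{-1}$.

Choose the two families of isomorphisms so that together they give the $W'$-equivariant structure of this sheaf. Then $c'/c''=1$.
\end{proof}

\subsection{The algebra of intertwining operators}
For $K\in\cH$ put
\[
A_{ab}(K)=\Hom(M_a\star K,M_b).
\]
These are $R$-bimodules. They have an associative product $A_{ab}(K)\times A_{bc}(K')\to A_{ac}(K\star K')$, given by $u\cdot u'=u'\circ(u\star1)$.

For $w\in W'$, let $E_w(K)$ be the quotient of $\Hom(K,R_w)\otimes_RS$ by the span of the maps that factor through some $K_s\star K'$ with $s\in J$. This definition involves only Soergel bimodules, so it is the same in the two cases.

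The map $\can:\D_w\to\Na_w$ becomes invertible after localization at $\fp$. Hence every $f\in\Hom(K,R_w)=\Hom(K,\Na_w)$ defines an element
\[
[f]_a=\tau_{a,w}\circ(1\star\can^{-1}f)\in A_{a,aw}(K)\otimes_SQ.
\]

\begin{Prop}\label{P:filt}
The pair $(M_a\star K,M_b)$ is good, and $A_{ab}(K)=0$ unless $J_a=J_b$. The $S$-modules $A_{ab}(K)$ and $E_w(K)$ are free. The maps $f\mapsto[f]_a$ give an isomorphism
\begin{equation}\label{E:gen}
\bigoplus_{w\in W',\ aw=b}E_w(K)\otimes_SQ\xrightarrow{\sim}A_{ab}(K)\otimes_SQ.
\end{equation}
For the filtration by $\ell(w)$, the associated graded module of $A_{ab}(K)$ is $\bigoplus E_w(K)$.
\end{Prop}

\begin{proof}
For $w$ minimal in $W_Jw$, let $j$ be the inclusion of the union of the cells in $W_Jw$. We claim that $j_!j^*K\cong K^w\star\D_w$ with $K^w\in\cH_J$.

It suffices to show that this property passes from $K$ to $K\star K_s$. If $ws\in W_Jw$, then $ws=s'w$ with $s'\in J$, and $\D_w\star K_s\cong K_{s'}\star\D_w$. Otherwise $ws$ is minimal in its coset. Then $j_!j^*(K\star K_s)$ is an extension between $K^w\star\D_w$ and $K^{ws}\star\D_w$, and it splits because pairs in $\cH$ are good.

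Write $K^w=\one^{\oplus r}\oplus K''$, where $K''$ is a sum of nonempty products of the $K_s$ with $s\in J$. Then $M_a\star K^w=M_a^{\oplus r}$. By Proposition~\ref{P:tau}, the pair $(M_a\star K,M_b)$ is good. Moreover, $A_{ab}(K)$ has a filtration whose graded pieces are the modules $\Hom(M_a\star j_!j^*K,M_b)=S^r$, for $w\in W'$ with $aw=b$.

Composition with $\tau_{a,w}$ maps
\[
\Hom(K,\Na_w)=\Hom(K^w,\one)=R^r\oplus\Hom(K'',\one)
\]
onto this piece, with kernel $\fp^{\oplus r}\oplus\Hom(K'',\one)$. The maps in the last summand factor through $K''\star\Na_w$, and hence through $K''\star K_w$. Conversely, a map factoring through $K_s\star K'$ with $s\in J$ lies in the kernel, since $M_a\star K_s=0$. So the graded piece is $E_w(K)$, and $[f]_a$ has leading term $f$. This also gives \eqref{E:gen}.
\end{proof}

We call the coordinates of an element under \eqref{E:gen} its \emph{components}. After localization at $\fp$, there is a unique isomorphism $\Na_w\star\Na_v\cong\Na_{wv}$ lifting $R_w\otimes_RR_v=R_{wv}$. Comparing the generators $\tau$ through it, we get
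\begin{equation}\label{E:prod}
[f]_a\cdot[f']_{aw}=[f\otimes f']_a\,c_a(w,v),\qquad f\in E_w(K),\ f'\in E_v(K').
\end{equation}
Here $c$ is a normalized cocycle with values in $Q$, and it extends the constants in \eqref{E:braid}. The next proposition implies that its values are nonzero. In particular, $\otimes$ is well defined on the modules $E_w$.

\begin{Prop}\label{P:square}
Let $t=t_I$ and $b=at$. The involution $\theta$ fixes at most one root $\beta\in\Phi_I^+$. Put $\varepsilon=\chi_a(\beta^\vee)$ if there is such a root, and $\varepsilon=0$ otherwise. In both cases,
\[
c_b(t,t)\in\varpi^{\varepsilon-\ell(t)}S^\times.
\]
\end{Prop}

\begin{proof}
Let $\tau':M_b\to M_a\star\Na_t$ be adjoint to $\tau_{b,t}$. Put $\nu=\tau_{a,t}\circ\can^{-1}\circ\tau'\in Q$. Since $\VV(\can)=D_t$, the definition of $c$ gives $\nu=c_b(t,t)D_t$ up to a unit. In $S$, the element $D_t$ is a constant times $\varpi^{\ell(t)}$. So we must show that $\nu$ is a unit times $\varpi^\varepsilon$.

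Choose $\lambda_+\in X_\RR^\theta$ with $\varpi(\lambda_+)>0$. Choose a generic $\lambda_-\in X_\RR^{-\theta}$ that is positive on the simple coroots of $J$. As $q$ decreases from $+\infty$ to $-\infty$, the point $q\lambda_++\lambda_-$ crosses exactly the walls of $\Phi_I^+-\Phi_J$. It crosses them one at a time, since two coroots with the same crossing time for all $\lambda_-$ are proportional.

We obtain a reduced word $t=s_1\cdots s_N$, with roots $\beta_i=s_1\cdots s_{i-1}\alpha_{s_i}$. The crossing times of $\beta_i$ and $\theta\beta_i$ are opposite, so $\theta\beta_i=\beta_{N+1-i}$. Hence for $i\le N/2$, the reflection $s_i$ is a complex ascent of $\theta*s_1*\dots*s_{i-1}$. The same holds for the reversed word, because $t$ commutes with $\theta$.

Thus $t=ur{u'}^{-1}$ with lengths adding, where $u$ and $u'$ are products of successive complex ascents. If $N$ is even, then $r=1$. If $N$ is odd, then $r$ is a simple reflection and $u\alpha_r=\beta$.

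Put $x=au$ and $x'=bu'$. By Lemma~\ref{L:rk1}(1) and adjunction, $\tau'$ and $\tau_{a,t}$ correspond to generators
\[
\D_{x'}\to\Na_x\star\Na_r,\qquad\D_x\star\D_r\to\Na_{x'}.
\]
The transpose of $\can$ for ${u'}^{-1}$ is $\can$ for $u'$, up to a unit. Hence the composite of these two maps through $\can^{-1}$ is a unit times $\nu\star\can:M_b\star\D_{u'}\to M_b\star\Na_{u'}$.

If $r=1$, it follows that $\nu$ is a unit. Otherwise Lemma~\ref{L:rk1}(4) computes the composite, and $\chi_x(\alpha_r^\vee)=\chi_a(\beta^\vee)$.
\end{proof}

\section{The comparison theorem}\label{S:comp}

Write $A^1$ and $A^2$ for the algebras $A$ of the real and the symmetric case.

\begin{Thm}\label{T:comp}
There are isomorphisms $A^1_{ab}(K)\cong A^2_{ab}(K)$ that are natural in $K\in\cH$ and compatible with units and products.
\end{Thm}

We fix $J$ as before. Through \eqref{E:gen}, both algebras are lattices in $\bigoplus_wE_w\otimes Q$. We will rescale the generators $\tau$ for $A^2$ by units of $S$, first to make the products agree and then to make the lattices agree.

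\subsection{Generators}\label{SS:gens}
Let $\preceq$ be the Bruhat order of $W'$. For $t=t_I$, choose $u_{a,t}\in A_{a,at}(K_t)$ with $t$-component $e_t$. Since $K_t\in\cH_I$, its only other possible component is at $1$.

For a reduced word $w=t_1\cdots t_k$, let $u_{a,w}$ be the product of the corresponding elements. By \eqref{E:prod}, its components are at elements $v\preceq w$, and its $w$-component is a unit times $e_w$. Every element of $E_w(K)$ factors through $e_w$. So Proposition~\ref{P:filt} shows that $A_{ab}(K)$ has an $S$-basis consisting of pullbacks of the $u_{a,w}$, whose leading components form bases of the $E_w(K)$. This has two consequences.
\begin{enumerate}
\item The algebra $A$ is generated by its units and the $u_{a,t}$, under sums, products and pullback along morphisms of $\cH$.
\item If $w$ is $\preceq$-maximal among the components of $u\in A_{ab}(K)$, then the $w$-component of $u$ lies in $E_w(K)$.
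\end{enumerate}

\subsection{Matching the products}\label{SS:rescale}
Let $\mathbf S$ be the ring of $S$-valued functions on the set of minimal parameters over $\theta$, with its action of $W'$. Call a family $g_t\in\mathbf S^\times$ \emph{coherent} if each $g_t$ is $t$-invariant and $g_t=w(g_{t'})$ whenever $tw=wt'\succ w$.

On a finite dihedral standard parabolic subgroup of $W'$, a coherent family extends equivariantly to all reflections. Hence the product $g_w=g_{t_1}\cdot t_1(g_{t_2})\cdots$ does not depend on the reduced word for $w$. Multiplying the generators $\tau_{a,w}$ by $g_w$ leaves $c(w,v)$ unchanged when lengths add, and multiplies $c(t,t)$ by $g_t^2$.

The ratio of the cocycles of $A^1$ and $A^2$ defines an extension of $W'$, with distinguished lifts $\dot w$. By Proposition~\ref{P:tau}, these lifts are multiplicative when lengths add. By Proposition~\ref{P:square}, $h_t=\dot t^2$ lies in $\mathbf S^\times$. The family $h_t$ is coherent, because $\dot t\dot w=\dot w\dot t'$ when $tw=wt'\succ w$.

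Choose a square root of each nonzero complex number. With the binomial series, this gives a $W'$-equivariant square root map on $S^\times$. So the family $\sqrt{h_t}$ is coherent. After rescaling by it, the lifts $\dot t$ satisfy the Coxeter relations, and the two cocycles are equal. We assume this from now on.

\subsection{Gluing along a wall}
If $at\ne a$, then $u_{a,t}=[e_t]_a$ in both algebras. Suppose that $at=a$, with $t=t_I$, and let $K\in\cH_I$. For $u\in A^i_{aa}(K)$, the element $\varpi u+u\varpi$ has no $t$-component. So the $1$-component of $u$ lies in $E_1(K)\varpi^{-1}$. Therefore
\begin{equation}\label{E:glue}
A^i_{aa}(K)=\big\{[f]+[g]\varpi^{-1}:\ f\in E_t(K),\ g\in E_1(K),\ g\equiv\phi_i(f)\bmod\varpi\big\}
\end{equation}
for a natural map $\phi_i:E_t/\varpi\to E_1/\varpi$. This map is determined by $\phi_i(e_t)$.

\begin{Lem}\label{L:domain}
Let $K,K'\in\cH_I$. If $g\in E_1(K)/\varpi$ and $g'\in E_1(K')/\varpi$ are nonzero, then so is $g\otimes g'\in E_1(K\star K')/\varpi$.
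\end{Lem}

\begin{proof}
Let $\mathfrak l$ be the semisimple Lie algebra of type $I$. Let $Z$ be its Verma module of highest weight $0$, and let $Z_J$ be the parabolic Verma quotient of type $J$. Let $\Theta_K$ be the combination of wall-crossing functors corresponding to $K$. Soergel's Struktursatz and its compatibility with wall-crossing \cite{S1} give
\[
\CC\otimes_R\Hom(K,K')=\Hom_{\mathfrak l}(\Theta_KZ,\Theta_{K'}Z),
\]
with $\star K_s$ corresponding to $\Theta_s$.

The kernel of $Z\to Z_J$ is the sum of the images of the $\Theta_sZ$ for $s\in J$. Also, no module $\Theta_{K'}\Theta_sZ$ with $s\in J$ maps nontrivially to $Z_J$. Hence
\[
E_1(K)\otimes_S\CC=\Hom(\Theta_KZ,Z_J)=\Hom(\Theta_KZ_J,Z_J),
\]
and the product is $g'\circ\Theta_{K'}(g)$.

The space $Y_\CC$ is the direct sum of its $W_I$-invariants and the span of $\Phi_I^\vee$, and the latter maps to zero in $S/\varpi$. So $E_1(K)/\varpi$, with its product, is obtained from $E_1(K)\otimes_S\CC$ by extending scalars to the power series ring $S/\varpi$. By taking lowest monomials, it suffices to prove the lemma over $\CC$.

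The module $Z_J$ is free of rank one over the enveloping algebra of the opposite nilradical, of dimension $n$ say. So its nonzero submodules have Gelfand--Kirillov dimension $n$, and its proper quotients have smaller dimension. If $g\ne0$, the cokernel of $\Theta_{K'}(g)$ is $\Theta_{K'}(\operatorname{coker}g)$, which has dimension less than $n$. It therefore has no nonzero map to $Z_J$. So $g'\circ\Theta_{K'}(g)=0$ forces $g'=0$.
\end{proof}

\begin{Lem}\label{L:sign}
We have $\phi_1=\pm\phi_2$.
\end{Lem}

\begin{proof}
All equalities below are modulo $\varpi$. Multiplying an element of \eqref{E:glue} by $g\in E_1$ on either side gives
\begin{equation}\label{E:lin}
\phi_i(f\otimes g)=\phi_i(f)\otimes g,\qquad\phi_i(g\otimes f)=g\otimes\phi_i(f).
\end{equation}
Let $f=e_t$, and let $g_i$ lift $\phi_i(f)$. Since $t\varpi=-\varpi$, the square of $[f]+[g_i]\varpi^{-1}$ is
\[
[f\otimes g_i-g_i\otimes f]\varpi^{-1}+[f\otimes f]\,c_a(t,t)+[g_i\otimes g_i]\varpi^{-2}.
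\]
This element again has the form \eqref{E:glue}.

Its $t$-component is integral, so $f\otimes g_i=g_i\otimes f$. Take $i=1$, apply $\phi_2$ and use \eqref{E:lin}. We get $g_2\otimes g_1=g_1\otimes g_2$.

Its $1$-component has at most a simple pole, and the term $[f\otimes f]\,c_a(t,t)$ is the same for $i=1,2$. Subtracting, we get $g_1\otimes g_1=g_2\otimes g_2$.

Thus $(g_1-g_2)\otimes(g_1+g_2)=0$, and Lemma~\ref{L:domain} applies.
\end{proof}

Define $\epsilon_t\in\mathbf S^\times$ as follows. Put $\epsilon_t(a)=-1$ if $at=a$ and $\phi_1\ne\phi_2$ for the pair $(a,t)$. Put $\epsilon_t(a)=1$ otherwise.

\begin{Lem}\label{L:coh}
The family $\epsilon_t$ is coherent.
\end{Lem}

\begin{proof}
Invariance under $t$ is clear. Let $v=tw=wt'\succ w$. Then $at=a$ if and only if $awt'=aw$, and we may assume that this holds.

For $f\in E_v(K)$, choose an element of $A^i_{a,aw}(K)$ with all components $\preceq v$ and with $v$-component $f$. Let $\psi_i(f)$ be the class of its $w$-component in $(E_w(K)\otimes Q)/E_w(K)$. Since $v$ covers $w$, this class is well defined by \ref{SS:gens}(2). The natural map $\psi_i$ is determined by its value on $e_t\otimes e_w$.

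Compute this value using $u_{a,t}\cdot u_{a,w}$, and let $g_i$ lift $\phi_i(e_t)$. For a sign $\epsilon$, we find that $\psi_1=\epsilon\psi_2$ if and only if
\[
(g_1-\epsilon g_2)\varpi^{-1}\otimes e_w\in E_w.
\]
This clearly holds if $\phi_1=\epsilon\phi_2$. Conversely, suppose it holds. Tensor with $e_{w^{-1}}$ and compose with the coevaluation. By \ref{SS:e} we get $(g_1-\epsilon g_2)\varpi^{-1}D_w\in E_1$. Since $w^{-1}\Phi_I^+\subset\Phi^+$, the element $D_w$ is prime to $\varpi$. Hence $\phi_1=\epsilon\phi_2$.

The same argument applied to $u_{a,w}\cdot u_{aw,t'}$ shows that $\psi_1=\epsilon\psi_2$ if and only if $\phi_1=\epsilon\phi_2$ for the pair $(aw,t')$. So $\epsilon_t(a)=\epsilon_{t'}(aw)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:comp}]
Rescale by the coherent family $\epsilon_t$. Since $\epsilon_t^2=1$, the cocycles remain equal. By Lemma~\ref{L:sign} we now have $\phi_1=\phi_2$ for all $(a,t)$. So the generators $u_{a,t}$ can be taken to be the same in both algebras. By \ref{SS:gens}(1), $A^1=A^2$.
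\end{proof}

\section{Parity vanishing and the decomposition theorem}\label{S:parity}

In this section we are in the symmetric case. The compact model is not a complex variety, so we compare it locally with one. Step 3 below adapts the purity arguments of \cite{LV,MS}; for loop groups see \cite{CY1,CY2}. A complex is \emph{even} if its $*$- and $!$-restrictions to all strata have cohomology only in even degrees.

\begin{Prop}\label{P:IC}
For every parameter $y$, the complex $P_y=\IC_y[-d(\theta_y)]$ is even, and it is a summand of a Bott--Samelson object of type $\theta_y$. Every Bott--Samelson object is a direct sum of even shifts of the $P_y$.
\end{Prop}

\begin{proof}
Let $F=M_a\star K_{s_1}\star\dots\star K_{s_n}$. Fix $\xi$ in the core of a stratum $\check\cX_\theta$, with $\theta=w\delta$, and put $\vt=\Ad\xi$.

\emph{Step 1: an algebraic model.} Let $\mathbf B\supset H/B$ be Kashiwara's flag scheme \cite{Ka}, with base point $o$. It carries actions of $N(T)$, of $\delta$ and of the completed group $\widehat U^-$, and it has $\PP^1$-fibrations $\pi_s$. Its quotient by a subgroup of finite codimension in $\widehat U^-$ is a smooth algebraic stack, locally of finite type. The pairs of points in relative position $\le v$ form a bundle over $\mathbf B$ whose fibre is a Schubert variety.

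Let $\Gamma=\widehat U^-\cap\vt\widehat U^-$. For a twisted involution $\eta=v\delta$ put
\[
\cZ_\eta=\Gamma^\vt\backslash\{b\in\mathbf B:(b,\vt b)\text{ has relative position }v\},
\]
and define $\cZ_{\le\eta}$ similarly. Since $\Gamma$ is pro-unipotent, these are the fixed stacks of the involution $(b,b')\mapsto(\vt b',\vt b)$ on the stacks of pairs modulo $\Gamma$. So they are algebraic and locally of finite type.

In characteristic zero, passing to fixed stacks of an involution preserves smoothness of stacks and of morphisms. Hence each $\cZ_\eta$ is smooth. For $L=L_{J_a}$, the morphism
\[
\cZ_{\le\theta_a}\to(L\vt_0)^\iota/(B\cap L),
\]
which sends $gB$ to the Levi component of $g^{-1}\xi g$, is smooth as well. Indeed, it comes from the relative position map to $(B\cap L)\backslash L\vt_0/(B\cap L)$.

By Remark~\ref{R:model}, $M_a$ is a clean local system with finite monodromy on the target. Pull it back and apply the functors $\pi_{s_i}^*\pi_{s_i*}$. The resulting complex $F_\cZ$ underlies a pure complex of Hodge modules of weight zero. By the decomposition theorem it is semisimple.

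Suppose $\eta*s\ne\eta$. Then $\cZ_\eta\cup\cZ_{\eta*s}$ is a $\PP^1$-bundle under $\pi_s$. The lower stratum is either a section or the fixed locus of a fibrewise involution. So, locally on the base, it is either the whole bundle or a divisor that is \'etale over the base. It follows that the cohomology sheaves of $F_\cZ$ are locally constant on strata. It also follows that
\begin{equation}\label{E:const}
\dim_b\cZ_\eta-d(\eta)\qquad(b\in H/B,\ b\in\cZ_\eta)
\end{equation}
is constant along lines. As $H/B$ is connected by chains of lines, \eqref{E:const} is independent of $b$.

\emph{Step 2: comparison with the compact model.} Let $q:H_c\to\check\cX$ be the map $q(k)=k^{-1}\xi k$. By base change, $q^*F$ is the pullback of $F_\cZ$ along $k\mapsto kB$. We claim that $q$ has a continuous section, sending $\xi$ to $1$, on a neighbourhood $\Omega$ of $\xi$ in any $\check\cX_{\le\eta}$.

Every point outside $\check\cX_\delta$ is conjugate under some $H_{c,\le s}$ to a point of a lower stratum. Also, $\check\cX_\delta$ is a finite union of torus orbits. So the part of $\check\cX_{\le\eta}$ conjugate to $\xi$ is open and closed, and it is the image of a compact semialgebraic subset of $H_c$.

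We construct local sections over any such image $C$ by induction on $\dim C$. There is a continuous semialgebraic section outside a closed subset $C'$ of smaller dimension, which we may assume contains $\xi$. Let $N$ be the closure of its image. Let $\sigma$ be a local section over $C'$. The function $\gamma(k)=\sigma(q(k))k^{-1}$ on $N\cap q^{-1}C'$ takes values in the stabilizer of $\xi$. Extend it to a neighbourhood in $N$ using a neighbourhood retraction. Then $k\mapsto\gamma(k)k$ and $\sigma$ descend to a local section over $C$, because $N\sqcup C'\to C$ is a closed surjection. This proves the claim.

We obtain a continuous map $\psi:\Omega\to\cZ_{\le\eta}$ that respects strata, with $\psi(\xi)=o$ and $F|_\Omega\cong\psi^*F_\cZ$.

\emph{Step 3: parity.} The stalks of $F_\cZ$ have only even weights. This is true for $M_a$, and it is preserved by $\pi_s^*\pi_{s*}$. Indeed, the strata of a line are points, $\CC^\times$, $\CC$ or $\PP^1$. On these, the compactly supported cohomology of a polarizable variation of weight $k$ comes from its constant part, and so has weights among $k$ and $k+2$.

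Now restrict $F_\cZ$ to the slice $\Gamma^\vt\backslash\Gamma o$. The restriction is a proper direct image from the fixed locus of an involution on a variety $\widetilde N$. Here $\widetilde N$ is the variety of galleries of type $(s_n,\dots,s_1,J_a,\delta s_1,\dots,\delta s_n)$ that start at $o$ and end in $\Gamma\vt o$. The product $(U\cap wU^-w^{-1})\times\widetilde N$ is open in a generalized Bott--Samelson variety. So the relative position of the middle step is a smooth morphism on $\widetilde N$, and it remains smooth on fixed loci. The restriction of $F_\cZ$ to the slice is therefore pure.

A multiple of the cocharacter $\rho+\theta\rho$ commutes with $\xi$ and contracts the slice to $o$. By the contraction principle, the stalk at $o$ is pure of weight zero. Since its weights are even, its odd cohomology vanishes. By Step 2, all stalks of $F$ are even.

Verdier duality commutes with $\star K_s$ up to an even shift. It takes $M_a$ to a clean rank one local system killed by the $K_s$ with $s\in J_a$, that is, to a shifted minimal object for $z^{-1}$. So \eqref{E:dim} shows that the $!$-restrictions of $F$ are even too.

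We can now use the formal properties of even complexes \cite[\S2]{JMW}. Each indecomposable even complex is an even shift of a unique complex $P_y$, which extends $\check\cL_y$ and is supported on the closure of its component. Restriction of morphisms between even complexes to an open union of strata is surjective. By Proposition~\ref{P:gen}, $P_y$ exists for every $y$ and is a summand of some $F$ of type $\theta_y$.

\emph{Step 4: $P_y$ is an intersection complex.} Let $i$ be the inclusion of a stratum below $\theta_y$. The map $i^!P_y\to i^*P_y$ is zero on cohomology sheaves. Otherwise, lifting morphisms would split a shift of some lower $P_x$ off $P_y$.

It follows that an endomorphism $\varphi$ of $P_y|_\Omega$ that vanishes on the top stratum is nilpotent. To see this, add one stratum at a time. If $\varphi$ vanishes off the new stratum, it factors through both $i_*i^!P_y$ and $i_*i^*P_y$. So $\varphi^2$ factors through $i^!P_y\to i^*P_y$. It is therefore zero on cohomology sheaves, and hence nilpotent.

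Suppose now that $\theta<\theta_y$, and write $F_\cZ=F'\oplus F''$ near $o$. Here $F'$ collects the shifted simple summands that have nonzero $\mathcal H^0$ at some point of $\psi(\Omega)\cap\cZ_{\theta_y}$. Each of these is supported on the closure of a component of $\cZ_{\theta_y}$ that meets $H/B$, and is generically in degree zero. By \eqref{E:const} and the support condition for intersection complexes, the stalk of $F'$ at $o$ lies in degrees less than $d(\theta_y)-d(\theta)$.

The identity of $P_y|_\Omega$ is the sum of a map through $\psi^*F'$ and a map through $\psi^*F''$. The second map vanishes on the top stratum, so it is nilpotent, and the first is invertible. Hence the stalk of $P_y$ at $\xi$ satisfies the same bound. Applying this to the Verdier dual gives the dual bound on the $!$-restrictions. So $P_y=\IC_y[-d(\theta_y)]$.
\end{proof}

\section{Koszul duality and its consequences}\label{S:KD}

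\subsection{The additive equivalence}
Let $\cC\subset\cM$ and $\check\cC\subset\cD$ be the categories of direct summands of sums of Bott--Samelson objects. In $\check\cC$ we use the completed morphism spaces. By Proposition~\ref{P:IC}, the objects of $\check\cC$ are the direct sums of the $P_y$, and these have local endomorphism rings. So both categories are idempotent complete.

If $K'^*$ denotes the dual of $K'$, then
\[
\Hom(M_a\star K,M_b\star K')=A_{ab}(K\star K'^*).
\]
Composition and the action of $\cH$ are expressed through the product of $A$ and the evaluation and coevaluation maps of $\cH$. Hence Theorem~\ref{T:comp} gives an equivalence of $\cH$-module categories
\[
\kappa:\check\cC\xrightarrow{\sim}\cC,
\]
which takes $M_a\star K$ to $M_a\star K$.

By Proposition~\ref{P:filt}, the odd Ext groups between the $P_y$ vanish. So $\kappa$ extends to $\SSC(\cD)$ by forgetting shifts, and it has properties (1) and (2) of Theorem~\ref{T:main}.

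By the same proposition, $\Ext^n$ vanishes on $\cC$ for $n\ne0$. So there is a fully faithful triangulated functor $K^b(\cC)\to\cM$. Its source is idempotent complete, so it is an equivalence by Proposition~\ref{P:gen}.

\subsection{End of the proof of Theorem~\ref{T:main}}
Let $y$ be a parameter over $\theta$. Since $P_y$ is even, the fibre of $P_y\to\check\Na_y$ has a flag of costandard objects from lower strata. By induction on $\theta$, the functor $\Hom(-,\check\Na_y)$ on $\check\cC$ has a finite resolution by representable functors. The resolution begins with $P_y$, and its other terms involve only $P_x$ with $\theta_x<\theta$.

Applying $\kappa$ to this complex gives an object $N_y\in K^b(\cC)=\cM$ with
\begin{equation}\label{E:N}
\Ext^\bullet(\kappa P,N_y)=\Hom(P,\check\Na_y)\qquad(P\in\check\cC),
\end{equation}
concentrated in degree zero.

The object $\kappa P_y$ is a summand of a Bott--Samelson object of type $\theta$. So $N_y$ is supported on $\cX_{\le\theta}$, and it agrees with $\kappa P_y$ on $\cX_\theta$. By \eqref{E:N} and Proposition~\ref{P:gen}, it receives no nonzero maps from objects supported on lower strata. Hence $N_y=j_*j^*\kappa P_y$, where $j$ is the inclusion of $\cX_\theta$.

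Now \eqref{E:N} shows that the complexes $j^*\kappa P_y$, for $y$ over $\theta$, are pairwise orthogonal and have endomorphism ring $R_\theta$. In particular they are indecomposable. By Proposition~\ref{P:gen}, each $\cL_x$ over $\theta$ is a summand of a direct sum of them, and so is one of them. The two families are indexed by the same finite set. Hence there is a permutation $y\mapsto y^\dagger$ with $j^*\kappa P_y\cong\cL_{y^\dagger}$.

Thus $N_y\cong\Na_{y^\dagger}$, and \eqref{E:N} is the first isomorphism in (4). The dual argument gives the second one, with the same permutation.

The modules $\Hom(P,\check\Na_y)$ and $\Hom(\check\D_y,P)$ are free over $R_\theta$, because $P$ is even. So $\Ext^\bullet(\kappa P,\Na_x)$ and $\Ext^\bullet(\D_x,\kappa P)$ are free and in degree zero for every $x$. This says that $\kappa P$ is tilting. Put $\cT_{y^\dagger}=\kappa P_y$.

Finally, let $\cT$ be any tilting sheaf, and let $\cL_x$ be a summand of its restriction to a maximal stratum of its support. The inclusion and the projection extend to maps $\cT_x\to\cT\to\cT_x$, because $\Ext^1(\D_y,\Na_{y'})=0$ for all $y,y'$. The composite is the identity on the top stratum. Since $\End(\cT_x)$ is local, it is invertible. So $\cT_x$ splits off, and by induction $\Tilt(\cM)=\cC$. This proves (3). \qed

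\subsection{Stalks of tilting sheaves}
By Proposition~\ref{P:IC}, the stalks of $\IC_y$ are described by the polynomials
\[
P_{x,y}(q)=\sum_i\big[\mathcal H^{2i-d(\theta_y)}(\IC_y)|_{\check\cX_{\theta_x}}:\check\cL_x\big]\,q^i.
\]
In finite type these are the polynomials of \cite{LV}. Comparing ranks in Theorem~\ref{T:main}(4) gives the following.

\begin{Cor}\label{C:mult}
The multiplicity of $\cL_{x^\dagger}$ in the restriction of $\cT_{y^\dagger}$ to $\cX_{\theta_x}$ is $P_{x,y}(1)$.
\end{Cor}

\subsection{Harish-Chandra modules}
Let $G$ be connected semisimple, and let $\omega=1$. Let $\xi_1,\dots,\xi_r$ represent the conjugacy classes in $\cX$. Every real form of $G$ occurs among the groups $G^{\xi_i}$ for suitable $\delta$ and $z$. Let $\mathrm{HC}_i$ be the category of Harish-Chandra modules of $G^{\xi_i}$ whose generalized infinitesimal character is that of the trivial representation.

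\begin{Cor}\label{C:HC}
Let $E^\bullet=\Ext^\bullet(\bigoplus_x\IC_x,\bigoplus_x\IC_x)$, computed in $\cD$. Then $\bigoplus_i\mathrm{HC}_i$ is equivalent to the category of finite-dimensional right $E^\bullet$-modules on which $E^n$ acts by zero for $n\gg0$.
\end{Cor}

\begin{proof}
Let $K_i$ be the complexified maximal compact subgroup of $G^{\xi_i}$. By Beilinson--Bernstein localization (see \cite{BG}), $\mathrm{HC}_i$ is the category of $K_i$-equivariant unipotently monodromic perverse sheaves on $G/U$. By \cite[\S5]{IY}, for any real form the Matsuki equivalence of \cite{MUV} takes the projective pro-covers of the simple objects to the indecomposable free-monodromic tilting sheaves. In \cite{IY} the latter are pro-objects.

Let $\mathfrak m$ be the maximal ideal of $R$. By Remark~\ref{R:model}, the system $(\cT_x\otimes^L_RR/\mathfrak m^n)_n$ is a pro-object of the category used in \cite{IY}. Its stalks and costalks are free-monodromic. They lie in the degrees required there, up to a shift depending only on $i$, since both perversity functions increase by one along complex ascents and are unchanged along the other ascents. This passage to pro-objects preserves morphism spaces, as one checks on a single stratum and then by d\'evissage.

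So the endomorphism ring of the sum of all projective pro-covers is $\End(\bigoplus_x\cT_x)$. By Theorem~\ref{T:main} this ring is $\prod_nE^n$. Its finite-dimensional modules are exactly those in the statement.
\end{proof}

\end{document}
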